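# The extremal process of log-correlated Gaussian fields, and the critical fractional Gaussian field in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the full extremal process of log-correlated Gaussian fields on $\mathbb Z^d$ from covariance asymptotics alone. Jointly with the field, it converges to a decorated Poisson process driven by the critical Gaussian multiplicative chaos of the limiting field. We identify the cluster law and the multiplicative constant. We then show that the theorem applies to the discrete fractional Gaussian field in its critical dimension $d=2s$, for every $d\ge1$ and every bounded Lipschitz domain. This includes the four-dimensional membrane model. We also find the limit law of the maximum for $d>2s$.

## 1. Introduction

De Nitti and Schweiger [DS] studied the lattice Gaussian field with precision operator $(-\Delta)^s$ and zero exterior condition. They proved that its maximum converges in law when $d<2s$. They left open the cases $d>2s$ and $d=2s$, singling out the second, in which the field should be log-correlated.

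That case is part of a general problem: to describe the extremes of an arbitrary log-correlated Gaussian field. The best previous results are the following.

- For the planar discrete free field, the maximum converges [BDZ]. Biskup and Louidor [BL1–3] obtained the extremal process and the cluster law, and identified the intensity as a multiple of critical chaos; see also [BGL]. These proofs use the Markov property.
- For $\star$-scale invariant fields, Madaule [Ma] treated the maximum, and Bertacco and Hairer [BH] the shape near extremal points.
- Under general covariance assumptions, Ding, Roy and Zeitouni [DRZ] proved convergence of the maximum. They proposed the problem of finding the extremal process and tying it to the derivative martingale measure [DRZ, Remark 1.5]. Ganguly and Kim [GK] proved level set estimates and Poisson–Dirichlet statistics in this setting.
- For the four-dimensional membrane model in a cube, Schweiger [Sc] proved convergence of the maximum. Ge, Li and Zhao [GLZ] proved that the positions and heights of local maxima converge to a Cox process, leaving its exact characterization open.

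We solve the problem of [DRZ] under the standard regularity assumption for critical chaos, and we settle both open cases of [DS].

### The universality theorem

Put
$$\gamma=\sqrt{2d},\qquad m(t)=\gamma t-\tfrac3{2\gamma}\log t,\qquad n=\log N,\qquad m_N=m(n).$$
For $S\subset\mathbb R^d$ let $S_N=\{x\in\mathbb Z^d:x/N\in S\}$. Let $B_r=\{u\in\mathbb Z^d:|u|_\infty\le r\}$.

Let $D\subset\mathbb R^d$ be bounded, open and nonempty. Let $X_N$ be a centred Gaussian field on $D_N$, extended by zero. We assume the following, uniformly in $x,y\in K_N$, for each compact $K\subset D$.

**(H1)** $\operatorname{Cov}(X_N(x),X_N(y))=n-\log(|x-y|\vee1)+O(1)$.

**(H2)** For each fixed $u\in\mathbb Z^d$, $\operatorname{Cov}(X_N(x),X_N(x+u))=n+f(x/N)-a(u)+o(1)$. Here $f$ is continuous and $a(0)=0$.

**(H3)** For each $\delta>0$ and $|x-y|\ge\delta N$, $\operatorname{Cov}(X_N(x),X_N(y))=\mathcal C(x/N,y/N)+o(1)$. Here $\mathcal C(p,q)=-\log|p-q|+L(p,q)$, with $L\in H^t_{\rm loc}(D\times D)$ for some $t>d$.

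These are assumptions (A.1)–(A.3) of [DRZ], together with the Sobolev condition on $L$. That condition makes $L$ continuous and ensures that the field $\Phi$ with covariance $\mathcal C$ has a critical chaos $\mu'$ (Fact A below). Set
$$Z(dp)=e^{d\,f(p)}\mu'(dp).$$

By (H2), the increments of $X_N$ converge to a centred Gaussian field $\phi$ on $\mathbb Z^d$ with $\phi(0)=0$ and $\operatorname{Var}(\phi(u)-\phi(v))=2a(u-v)$. Define
$$\chi=\phi+\gamma a,\qquad \mathcal A_r=\{\chi\ge0\text{ on }B_r\},\qquad \nu_r=\sqrt{\log r}\;\mathbb P(\chi\in\cdot\,,\ \mathcal A_r).$$

Fix $r_N\to\infty$ with $r_N/N\to0$. The *full extremal process* is
$$\eta_N=\sum_{x\in D_N}\mathbf 1\Big\{X_N(x)=\max_{x+B_{r_N}}X_N\Big\}\,\delta_{(x/N,\;X_N(x)-m_N,\;X_N(x)-X_N(x+\cdot))}.$$
We test it against bounded continuous functions of $(p,h,\omega)$ that vanish unless $(p,h)$ lies in a compact subset of $D\times(-\infty,\infty]$. Write $\langle X_N,\psi\rangle=N^{-d}\sum_xX_N(x)\psi(x/N)$.

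**Theorem 1.** Assume (H1)–(H3).

(a) The measures $\nu_r$ converge weakly on $\mathbb R^{\mathbb Z^d}$ to a measure $\nu$ with total mass
$$\kappa=\lim_{r\to\infty}\sqrt{\log r}\;\mathbb P(\mathcal A_r)\in(0,\infty).$$
For $\nu$-almost every $\omega$, we have $\omega(u)>\omega(0)=0$ for $u\ne0$, and $\omega(u)\to\infty$ as $|u|\to\infty$.

(b) For every $\psi\in C_c^\infty(D)$, the pair $(\langle X_N,\psi\rangle,\eta_N)$ converges in law to $(\langle\Phi,\psi\rangle,\eta)$. Conditionally on $\Phi$, the process $\eta$ is Poisson with intensity
$$Z(dp)\otimes e^{-\gamma h}\,dh\otimes\nu(d\omega).$$

(c) Suppose also that, for every $H$,
$$\lim_{\delta\to0}\limsup_{N\to\infty}\mathbb P\big(\exists x\in D_N:\operatorname{dist}(x/N,\partial D)<\delta,\ X_N(x)>m_N-H\big)=0.\tag{B}$$
Then $Z(D)<\infty$ almost surely, and (b) holds for test functions on $\bar D$. In particular,
$$\mathbb P\big(\max_{D_N}X_N\le m_N+t\big)\longrightarrow\mathbb E\exp\big(-\kappa\gamma^{-1}e^{-\gamma t}Z(D)\big).$$

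In a cube, (B) follows from assumption (A.0) of [DRZ] by their Proposition 1.1.

### Fractional fields

Let $(-\Delta)^s$ be the operator on $\mathbb Z^d$ with symbol $\Sigma(\vartheta)=\big(\sum_j4\sin^2(\vartheta_j/2)\big)^s$. Let $\varphi_N$ vanish outside $D_N$ and have density proportional to $\exp\big(-\frac12\sum_x\varphi(x)(-\Delta)^s\varphi(x)\big)$. The field of [DS] with mesh $1/N$ is $N^{d/2-s}\varphi_N(N\,\cdot)$.

**Theorem 2.** Let $d\ge1$, $s=d/2$, and let $D$ be a bounded Lipschitz domain. Put $c_d=|\mathbb S^{d-1}|/(2\pi)^d$. Then $X_N=\varphi_N/\sqrt{c_d}$ satisfies (H1)–(H3) and (B), so all conclusions of Theorem 1 hold. Here $\sqrt{c_d}\,\Phi$ is the continuum fractional Gaussian field on $D$, the function $L$ is smooth, and
$$a(u)=\frac1{|\mathbb S^{d-1}|}\int_{[-\pi,\pi]^d}\frac{1-\cos(u\cdot\vartheta)}{\Sigma(\vartheta)}\,d\vartheta,\qquad f(p)=L(p,p)+\lim_{|u|\to\infty}\big(a(u)-\log|u|\big).$$

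Throughout, $\mathcal N$ is a standard Gaussian variable independent of everything else.

**Theorem 3.** Let $0<2s<d$, and let $D$ be a bounded Lipschitz domain. Put $v_\infty=(2\pi)^{-d}\int_{[-\pi,\pi]^d}\Sigma^{-1}$, and define $b_N$ by $\mathbb P(\mathcal N>b_N)=1/|D_N|$. Then
$$\mathbb P\big(\max_{D_N}\varphi_N\le\sqrt{v_\infty}\,(b_N+t/b_N)\big)\longrightarrow\exp(-e^{-t}).$$

### Method

The main observation is that a determining family of Laplace functionals of the extremal process, clusters included, has the form $\mathbb P(X_N\le m_N+\beta)$ for an independent *random barrier* $\beta$. Slepian's inequality applies to such probabilities. We compute them uniformly in the barrier. This uniformity also yields the cluster law, without any Markov property or scale decomposition of $X_N$.

Several ingredients are borrowed. Approximation by a coarse, an intermediate and a local field, and the truncated second moment method, come from [BDZ, DRZ]. The variance-preserving perturbation comes from [BL1]. The change of measure at a maximizer is in the spirit of [DY]. A cut-off fundamental solution was used for the bilaplacian in [Sc].

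## 2. Quoted results and a tail bound

Let $\Phi_R$ be the convolution of $\Phi$ with a fixed smooth, radial, compactly supported probability density, rescaled to length $1/R$. Put
$$v_R=\operatorname{Var}\Phi_R,\qquad \mu_R=e^{\gamma\Phi_R-dv_R},\qquad \mu_R'=(\gamma v_R-\Phi_R)\mu_R.$$

**Fact A** ([DRSV, P1, JSW]; see [P2, §2]). There is a nontrivial, non-atomic random Radon measure $\mu'$ on $D$ such that, for $g\in C_c(D)$, in probability,
$$\int g\,\mu'_R\,dp\to\int g\,d\mu',\qquad \sqrt{\log R}\int g\,\mu_R\,dp\to\sqrt{2/\pi}\int g\,d\mu'.$$

**Fact B** ([DRZ, Proposition 1.1 and Theorem 1.2]). Let $U_N$ be centred Gaussian fields on lattice cubes of side $N$, satisfying (H1) on the whole cube with error at most $\alpha$. Then $\max U_N-m_N$ is tight. For $z\ge1$, $H\ge0$ and any subset $S$ of the cube,
$$\mathbb P(\max U_N\ge m_N+z)\le C_\alpha ze^{-\gamma z-z^2/(C_\alpha n)},\qquad \mathbb P(\max_SU_N\ge m_N-H)\le C_{\alpha,H}\big(|S|/N^d\big)^{1/2}.$$

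We also use two classical inequalities.

- **Slepian.** If centred Gaussian vectors $U,V$ have equal variances and $\operatorname{Cov}U\le\operatorname{Cov}V$ entrywise, then $\mathbb P(U\le b)\le\mathbb P(V\le b)$ for every threshold vector $b$.
- **Chen–Stein** [AGG]. Let $\sim$ be a symmetric reflexive relation, and let each event $G_i$ be independent of $\{G_j:j\not\sim i\}$. Then
$$\Big|\mathbb P(\text{no }G_i\text{ occurs})-e^{-\sum_i\mathbb P(G_i)}\Big|\le\sum_{i\sim j}\mathbb P(G_i)\mathbb P(G_j)+\sum_{i\sim j,\,i\ne j}\mathbb P(G_i\cap G_j).$$

Call a centred Gaussian field *$(t,\alpha)$-logarithmic* if its covariance is within $\alpha$ of $\min(t,-\log|p-q|)$.

**Lemma 4.** Let $t\ge1$, and let $\mathcal Q$ be a cube with side in $[1/\alpha,\alpha]$. Suppose that either $U$ is $(t,\alpha)$-logarithmic on $\mathcal Q\cap e^{-t}\mathbb Z^d$, or $U$ is continuous and $(t,\alpha)$-logarithmic on $\mathcal Q$ with $\alpha e^t$-Lipschitz covariance. Then, with $C=C(\alpha,d)$,
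$$\mathbb P(\sup U>m(t)+z)\le C(1+z_+)e^{-\gamma z-z_+^2/(Ct)}\qquad(z\in\mathbb R).$$

*Proof.* The first case follows from Fact B. In the second, choose $\delta\asymp e^{-t}$ dividing the side of $\mathcal Q$. Let $[p]_j$ be $p$ rounded down to the grid in $\mathcal Q$ of mesh $2^{-j}\delta$. Take weights $c_j\propto j^{-3}$ with sum one. Then $U=\sum_{j\ge1}c_jU_j$, where
$$U_j(p)=U([p]_0)+c_j^{-1}\big(U([p]_j)-U([p]_{j-1})\big).$$
The values of $U_j$ form $2^{dj}$ fields on the coarsest grid, one for each offset $[p]_j-[p]_0$. Their covariances differ from that of $U$ by $O(c_j^{-2}2^{-j})=O(1)$. Apply Fact B to each at level $m(t)+z+\gamma j$. Since $\sum_j j2^{dj}e^{-2dj}$ and $\sum_j jc_j$ are finite, a union bound gives the claim. ∎

## 3. Poisson approximation for a model field

Let $W$ be the continuous centred Gaussian field on $[0,\infty)\times\mathbb R^d$ with
$$\mathbb E\,W_t(w)W_{t'}(w')=\int_0^{t\wedge t'}\prod_{k=1}^d\big(1-e^r|w_k-w'_k|\big)_+\,dr.$$
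It has independent increments in $t$, and each $W_\cdot(w)$ is a Brownian motion. Put $\tau=(-\log|w-w'|_\infty)_+$. The motions at $w$ and $w'$ have independent increments after time $\tau$, and
$$t\wedge\tau-d\le\mathbb E\,W_t(w)W_t(w')\le t\wedge\tau.\tag{1}$$
Lemma 4 applies to $W_t$ on unit cubes.

For a random variable $\xi\in[-\infty,\infty)$, define
$$I(\xi)=\sqrt{2/\pi}\int_0^\infty ye^{\gamma y}\,\mathbb P(\xi>y)\,dy.$$

**Lemma 5.** Fix $\alpha$. Let $\ell\ge\ell_0(\alpha)$, $M\ge1$ and $T\ge T_0(\alpha,\ell,M)$. For $i$ in a finite subset of $\mathbb Z^d$, put $w_i=e^{-T}i$ and let $1\le z_*\le z_i\le M\sqrt T$. Let the $\xi_i$ be independent of each other and of $W$, with
$$e^{\gamma y}\,\mathbb P(\xi_i>y)\le\alpha\ell^{-1}e^{-y_+/\sqrt\ell}\qquad(y\in\mathbb R).\tag{2}$$
With $\mathcal Q$ ranging over the cubes $k+[0,1)^d$, $k\in\mathbb Z^d$, that contain some $w_i$, put
$$\mathcal M_0=e^{-dT}\sum_ie^{-\gamma z_i},\qquad \mathcal M_1=e^{-dT}\sum_iz_ie^{-\gamma z_i},\qquad \mathcal M_*=\sum_{\mathcal Q}\max_{w_i\in\mathcal Q}z_ie^{-\gamma z_i}.$$
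Then $\mathbb P\big(W_T(w_i)+\xi_i\le m(T)+z_i\text{ for all }i\big)$ differs from
$$\exp\Big(-e^{-dT}\sum_iI(\xi_i)\,z_ie^{-\gamma z_i-z_i^2/(2T)}\Big)$$
by at most
$$C(\alpha,d)\big[(\ell^{-1/3}+z_*^{-1})\mathcal M_1+\ell^{1/6}\mathcal M_0+\ell^{-2}\mathcal M_*\big].$$

*Proof.* Put $\lambda=m(T)/T$. Then $e^{-\lambda^2T/2}\sim T^{3/2}e^{-dT}$, and $e^{-\lambda z}\sim e^{-\gamma z}$ uniformly for $|z|\le M\sqrt T$. By concavity, $(t/T)\log T\le\log(1+t)$ on $[0,T]$. Hence
$$e^{dt-\lambda^2t/2}\le(1+t)^{3/2}\quad(0\le t\le T),\qquad \lambda t\ge m(t)-C\quad(1\le t\le T+1).\tag{3}$$
Define
$$S^i_t=z_i+\lambda t-W_t(w_i),\qquad E_i=\{\xi_i>S^i_T\},\qquad G_i=E_i\cap\{S^i>0\text{ on }[0,T]\}.$$
We must estimate the probability that no $E_i$ occurs.

Up to time $t$, the law of $S^i$ has density $e^{\lambda(S_t-z_i)-\lambda^2t/2}$ with respect to Brownian motion started at $z_i$. The transition density of Brownian motion killed at zero is
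$$\pi_t(z,y)=\frac{e^{-(z-y)^2/(2t)}}{\sqrt{2\pi t}}\big(1-e^{-2zy/t}\big)\le zy\,t^{-3/2}e^{-(z-y)^2/(2t)}.$$

**Step 1: first moment.** By (2) and dominated convergence, uniformly as $T\to\infty$,
$$\begin{aligned}\mathbb P(G_i)&=e^{-\lambda^2T/2-\lambda z_i}\int_0^\infty\pi_T(z_i,y)e^{\lambda y}\,\mathbb P(\xi_i>y)\,dy\\&=e^{-dT}z_ie^{-\gamma z_i}\big(I(\xi_i)e^{-z_i^2/(2T)}+o(1)\big).\end{aligned}$$

**Step 2: second moment.** Write $i\sim j$ if $|i-j|_\infty<e^T$. This is a valid dependency relation. Since $ze^{-\gamma z}$ decreases on $[1,\infty)$, Step 1 gives $\sum_{i\sim j}\mathbb P(G_i)\mathbb P(G_j)\le C\mathcal M_1/z_*$.

For distinct $i\sim j$, put $t=\log|i-j|_\infty$ and $\tau=T-t$. Given the past at time $\tau$, the two continuations are independent. By (2), a continuation from height $y>0$ succeeds with probability at most
$$Ce^{-\lambda^2t/2-\lambda y}(1+y)\,\epsilon(t),\qquad \epsilon(t)=\min\big(\ell^{-1},(1+t)^{-3/2}\big).$$
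Let $\bar S=(S^i+S^j)/2$ and $\bar z=(z_i+z_j)/2$. The arithmetic–geometric mean inequality gives
$$\mathbb P(G_i\cap G_j)\le Ce^{-\lambda^2t}\epsilon(t)^2\,\mathbb E\big[(1+\bar S_\tau)^2e^{-2\lambda\bar S_\tau};\ \bar S>0\text{ on }[0,\tau]\big].$$

By (1), at each time $r\le\tau$ the martingale part of $\bar S$ has variance $v(r)\in[r-d/2,r]$. So $\bar S_r+\gamma d/2-\lambda(r-v(r))$ lies between $\bar S_r$ and $\bar S_r+\gamma d/2$. In the clock $v$ it is a Brownian motion with drift $\lambda$. Also, for $z\ge1$,
$$\int_0^\infty\pi_v(z,y)(1+y)^2e^{-y}\,dy\le Cz(z^2+v)^{-3/2}.$$
This is immediate for $v\ge z^2$. For $v<z^2$, use $\pi_v(z,y)\le Cyz^{-2}$ when $y\le z/2$, and $(1+y)^2e^{-y}\le Cz^{-2}$ otherwise. Therefore
$$\mathbb P(G_i\cap G_j)\le Ce^{-\lambda^2(T+t)/2}\epsilon(t)^2\,\bar ze^{-\gamma\bar z}\,(z_*^2+T-t)^{-3/2}.$$

Now $\bar ze^{-\gamma\bar z}\le z_ie^{-\gamma z_i}+z_je^{-\gamma z_j}$. For each $i$, there are $O(e^{dk})$ indices $j$ with $t\in[k,k+1)$. By (3), the sum over pairs is at most
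$$C\mathcal M_1\sum_{0\le k\le T}\frac{T^{3/2}(1+k)^{3/2}\epsilon(k)^2}{(z_*^2+T-k)^{3/2}}\le C\mathcal M_1(\ell^{-1/3}+z_*^{-1}).$$
The two terms come from $k\le T/2$ and $k>T/2$. Chen–Stein now proves the lemma with $G_i$ in place of $E_i$.

**Step 3: an a priori barrier.** Let
$$A=\ell^{1/6},\qquad t_*=\min(t,|T-t|),\qquad \Psi(t)=3\log(1+t_*/\ell).$$
For large $\ell$ we have $A+\Psi(t)\ge A/2+3\log(1+t_*)$.

Fix a cube $\mathcal Q$ and let $z$ be the least $z_i$ with $w_i\in\mathcal Q$. By the strong Markov property,
$$\mathbb P\Big(\sup_{t\le k}\max_{w_i\in\mathcal Q}W_t(w_i)>y\Big)\le2\,\mathbb P\Big(\sup_{\mathcal Q}W_k\ge y\Big).$$
By Lemma 4 and (3), the probability that one of these $S^i$ goes below $-A-\Psi$ during $[k-1,k]\cap[0,T]$ is at most $Cze^{-\gamma z}e^{-A/2}(1+k_*)^{-3}$. Sum over $k$ and $\mathcal Q$. Outside an event of probability $C\ell^{-2}\mathcal M_*$, we have $S^i\ge-A-\Psi$ for every $i$.

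**Step 4: comparison of the two barriers.** Let $S$ be a Brownian bridge on $[0,T]$ with positive endpoints, and let $l$ be its mean. The function $\Psi$ is concave and vanishes at $0$ and $T$. Put $\varrho=-\Psi''\ge0$. The Cameron–Martin formula gives
$$\mathbb P(S+\Psi\ge0)\le\mathbb E\big[e^{\int(S-l)\,d\varrho};\ S\ge0\big].$$
Conditioned on $S\ge0$, the process $S$ is a three-dimensional Bessel bridge. By the triangle inequality it can be coupled so that $S-l\le|\mathbf b|$, where $\mathbf b$ is a Brownian bridge in $\mathbb R^3$ from $0$ to $0$. Since $\int\sqrt{t_*}\,d\varrho\le C\ell^{-1/2}$, Jensen's inequality gives $\mathbb Ee^{\int|\mathbf b|\,d\varrho}\le1+C\ell^{-1/2}$.

Thus, for Brownian motion from $z$, the density of $S_T$ on $\{S\ge-A-\Psi\}$ is at most $(1+C\ell^{-1/2})\pi_T(z+A,y+A)$. For $y\ge-A$,
$$\pi_T(z+A,y+A)-\pi_T(z,y)\mathbf 1_{y>0}\le T^{-3/2}A(z+y_++A).$$
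Integrating against (2) gives
$$\mathbb P\big(E_i\setminus G_i,\ S^i\ge-A-\Psi\big)\le Ce^{-dT}e^{-\gamma z_i}\big(\ell^{-1/3}z_i+\ell^{1/6}\big).$$
Summing over $i$ completes the proof. ∎

## 4. Uniform asymptotics for barriers

Fix $H$. A *barrier* is a function $b:\mathbb Z^d\to[-H,H]\cup\{\infty\}$. In this section, constants may depend on $H$. The notation $o(1)$ refers to $N\to\infty$ followed by $R\to\infty$, uniformly over barriers. For a field $U$, write $\Gamma_U(x,y)=\frac12\mathbb E(U(x)-U(y))^2$.

### 4.1 The local field

For a large integer $R$, set
$$\ell=\log R,\qquad\theta=\ell^{1/4},\qquad\sigma_\pm=\sqrt{1\pm\theta/\ell},\qquad R'=\lfloor R/\ell\rfloor.$$
Let $Q_R=\{0,\dots,R-1\}^d$. Its *core* is $Q_R^\circ=\{x:x+B_{R'}\subset Q_R\}$. The sets $Ri+Q_R$, $i\in\mathbb Z^d$, are called *blocks*. Write $b_i=b(Ri+\cdot)$.

By (H1) and (H2), $a(u)=\log(|u|\vee1)+O(1)$. Since $\sqrt a$ is subadditive, $a(u)=0$ would imply $a(ju)=0$ for all $j$. Hence $\inf_{u\ne0}a(u)>0$.

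Let $Y^0$ be $\phi$ on $Q_R$ minus its average over $Q_R$. Its covariance is $\ell-a(u-u')+O(1)$. Put $v=\operatorname{Var}Y^0$ and $Y_R=Y^0\sqrt{\ell/v}$. Then $Y_R$ has variance $\ell$, and
$$\Gamma_{Y_R}(u,u')=\frac{\ell\,\big[a(u-u')-\frac12(\sqrt{v(u)}-\sqrt{v(u')})^2\big]}{\sqrt{v(u)v(u')}}=a(u-u')\big(1+O(1/\ell)\big).\tag{4}$$
With $\xi_R(b)=\max_{Q_R}(Y_R-\gamma\ell-b)$, define
$$I_R(b)=I(\xi_R(b)),\qquad J_R(b)=\gamma^{-1}\sqrt\ell\;\mathbb Ee^{\gamma\xi_R(b)}.$$

**Lemma 6.** Let
$$\xi=\max_u\big(\sigma_u(Y_R(u)-\gamma\ell)-b(u)+\epsilon_u\big),$$
where $u$ ranges over $Q_R$ or over $Q_R^\circ$. Assume $|\sigma_u-1|\le\ell^{-3/4}$ and $\max_u|\epsilon_u|=o(1)$. Then $\xi$ satisfies (2) with $\alpha$ independent of $R$ and $b$. Moreover,
$$I(\xi)=I_R(b)+o(1),\qquad\gamma^{-1}\sqrt\ell\;\mathbb Ee^{\gamma\xi}=J_R(b)+o(1).$$

*Proof.* Lemma 4 gives
$$\mathbb P(\max Y_R>\gamma\ell+y)\le C\ell^{-1}e^{-\gamma y-y_+^2/(C\ell)}.\tag{5}$$
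If $\xi>y$, then $\max Y_R-\gamma\ell>y-C-2|y|\ell^{-3/4}$. This proves (2) for $y\ge-\sqrt\ell$, and (2) is trivial for smaller $y$.

Both functionals are integrals of $e^{\gamma y}\mathbb P(\xi>y)$, with weights $\sqrt{2/\pi}\,y_+$ and $\sqrt\ell$. By (2) and the trivial bound $e^{\gamma y}$, they are bounded, and the range $|y|>\ell^{2/3}$ is negligible. On the remaining range, $\sigma_u$ and $\epsilon_u$ shift the level by $o(1)$.

Finally, $|Q_R\setminus Q_R^\circ|\le CR^d/\ell$. By a Gaussian union bound, deleting these sites changes $e^{\gamma y}\mathbb P(\xi>y)$ by at most $C\ell^{-3/2}e^{-y^2/(2\ell)}$ on that range. This contributes $O(\ell^{-1/2})$ to either integral. ∎

Below, the $Y^i$ are independent copies of $Y_R$, independent of $W$ and $\Phi$. Set
$$\xi_i^+=\max_{Q_R^\circ}\big(\sigma_-(Y^i-\gamma\ell)-b_i\big),\qquad \xi_i^-=\max_{Q_R}\big(\sigma_+(Y^i-\gamma\ell)-b_i\big).$$
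If $x,y$ lie in distinct blocks $i,j$, then
$$|x-y|\le CR|i-j|,\qquad\text{and}\qquad|x-y|\ge cR|i-j|/\ell\ \text{ if both lie in cores.}\tag{6}$$

### 4.2 The microscopic comparison

**Proposition 7.** We have $J_N(b)=\bar I+o(1)$, where $\bar I=(R/N)^d\sum_{i:\,Ri\in Q_N}I_R(b_i)$.

*Proof.* We may take $b=\infty$ outside $Q_N$, since this affects a vanishing fraction of the blocks. Put $T=n-\ell$ and
$$V^\pm(Ri+u)=W_T(e^{-T}i)+\sigma_\mp Y^i(u).$$
We use $V^+$ only on cores. The variance of $V^\pm$ is $n\mp\theta$.

For large $R$ and then large $N$, we have $\Gamma_{V^+}\le\Gamma_{Y_N}\le\Gamma_{V^-}$. Within a block this follows from (4). Between blocks it follows from (6) and $\theta\gg\log\ell$, because
$$\Gamma_{V^\pm}=\log(R|i-j|)\mp\theta+O(1),\qquad\Gamma_{Y_N}=\log|x-y|+O(1).$$

Define
$$\Xi=\max(Y_N-b)-m_N,\qquad\Xi^\pm=\max_i\big(W_T(e^{-T}i)+\xi_i^\pm\big)-m(T).$$
Then $\max(V^\pm-b)-m_N=\Xi^\pm\mp\gamma\theta/2+o(1)$. Apply Slepian's inequality to the pair $V^++\sqrt\theta\mathcal N$, $Y_N$, and to the pair $Y_N+\sqrt\theta\mathcal N$, $V^-$. With $\Theta=\sqrt\theta\mathcal N-\gamma\theta/2$, we obtain the stochastic inequalities
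$$\Xi^++\Theta\preceq\Xi+o(1),\qquad\Xi+\Theta\preceq\Xi^-+o(1).$$

Write $\mathcal J_M(\Xi)=n^{-1}\int_{-\infty}^{M\sqrt n}e^{\gamma z}\,\mathbb P(\Xi>z)\,dz$. Since $\mathbb E[e^{\gamma\Theta};\Theta\le\sqrt n]\to1$, for fixed $M\ge2$ these inequalities give
$$(1-o(1))\,\mathcal J_{M-1}(\Xi^+)\le\mathcal J_M(\Xi)\le(1+o(1))\,\mathcal J_{M+1}(\Xi^-).$$

Apply Lemmas 5 and 6 with all $z_i=z$. For $1\le z\le(M+1)\sqrt n$,
$$\mathbb P(\Xi^\pm>z)=ze^{-\gamma z}\big(\bar Ie^{-z^2/(2T)}+o(1)\big)+O(\ell^{1/6}e^{-\gamma z}).$$
Thus $\mathcal J_{M'}(\Xi^\pm)=(1-e^{-M'^2/2})\bar I+o(1)$ for $M'=M-1$ and $M'=M+1$.

Finally, $J_N(b)=\mathcal J_\infty(\Xi)$, and Lemma 4 gives $\mathcal J_\infty(\Xi)-\mathcal J_M(\Xi)\le Ce^{-M^2/C}$. Let $M\to\infty$. ∎

Take expectations in Proposition 7. For every stationary random barrier $\beta$, the limit $\Lambda(\beta)=\lim_N\mathbb EJ_N(\beta)$ exists, and
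$$\lim_{R\to\infty}\ \sup_\beta\,\big|\mathbb EI_R(\beta)-\Lambda(\beta)\big|=0.\tag{7}$$

### 4.3 The macroscopic comparison

**Proposition 8.** Assume (H1)–(H3). Let $K\subset D$ be compact, and assume $\operatorname{Var}X_N=n$ on $K_N$. Uniformly over barriers equal to $\infty$ outside $K_N$,
$$\mathbb P(X_N\le m_N+b)=\mathbb E\exp\Big(-\int I_R\big(b_{\lfloor Np/R\rfloor}\big)\,\mu'_R(p)_+\,dp\Big)+o(1).$$

*Proof.* Let $K'\subset D$ be a finite union of closed cubes whose interior contains $K$. On $K'$, the field $\Phi_R$ is $(\ell,C)$-logarithmic and has $CR$-Lipschitz covariance. The same is true of $\tilde\Phi_R=\Phi_R\sqrt{\ell/v_R}$. By continuity of $L$, the covariance of $\Phi_R$ is $\mathcal C(p,q)+o(1)$ when $|p-q|\ge\frac12R^{-1/2}$.

**Step 1: two comparison fields.** Put $T=n-2\ell$, $p_i=Ri/N$ and $w_i=e^{-T}i=Rp_i$. Define
$$X^\pm(Ri+u)=\sigma_\pm\tilde\Phi_R(p_i)+W_T(w_i)+\sigma_\mp Y^i(u).$$
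Again $X^+$ is used only on cores. Both fields have variance $n$. We claim that
$$\operatorname{Cov}X^-\le\operatorname{Cov}X_N\le\operatorname{Cov}X^+\tag{8}$$
holds exactly when $|x-y|\le N/\sqrt R$, and up to $o(1)$ otherwise.

- Within a block, use (4) and (H2).
- For distinct blocks with $|x-y|\le N/\sqrt R$, put $t=-\log|p_i-p_j|\ge\ell/2-1$. By (1), $\operatorname{Cov}X^\pm=t\pm(\theta/\ell)\min(t,\ell)+O(1)$. Now use (H1), (6) and $\theta\gg\log\ell$.
- For $|x-y|>N/\sqrt R$, we have $\operatorname{Cov}X^\pm=\big(1\pm\theta/\ell+O(1/\ell)\big)(\mathcal C+o(1))$. Use (H3) and the fact that $\mathcal C$ is bounded below on $K'\times K'$.

To remove the $o(1)$ error, replace the larger field $U$ in either comparison by $\sqrt{1-\epsilon/n}\,U+\sqrt\epsilon\,\mathcal N$, for a suitable $\epsilon=\epsilon_R\to0$. This preserves variances and increases all covariances. In the third regime it increases them by at least $\epsilon/2$. Its effect on the event $\{U\le m_N+b\}$ is to shift the barrier by $O(\epsilon+\sqrt\epsilon\,|\mathcal N|)$. Slepian's inequality therefore gives, with $\epsilon'=o(1)$,
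$$\mathbb P(X^-\le m_N+b-\epsilon')-\epsilon'\le\mathbb P(X_N\le m_N+b)\le\mathbb P(X^+\le m_N+b+\epsilon')+\epsilon'.$$

We have $m_N=m(T)+\gamma\ell(\sigma_++\sigma_-)+o(1)$. So the two outer events have the form
$$\big\{W_T(w_i)+\xi_i^\pm+o(1)\le m(T)+z(p_i)\text{ for all }i\big\},\qquad z=\sigma_\pm(\gamma\ell-\tilde\Phi_R).$$

**Step 2: the coarse field.** By Lemma 4, $z_*=\min_{K'}z\to\infty$ in probability, and $\max_{K'}z\le3\gamma\ell$ with probability tending to one. We may thus apply Lemma 5 conditionally on $\Phi$. As $N\to\infty$, the sums $e^{-dT}\sum_i$ become integrals $R^d\int dp$, and $e^{-z^2/(2T)}\to1$. In view of Lemma 6, it suffices to prove
$$\int_{K'}\big|R^dze^{-\gamma z}-\mu'_R\big|\xrightarrow{\ \mathbb P\ }0,\quad \int_{K'}|\mu'_R|=O_{\mathbb P}(1),\quad R^d\!\int_{K'}e^{-\gamma z}=O_{\mathbb P}(\ell^{-1/2}),\quad\mathcal M_*=O_{\mathbb P}(\ell).$$

Put $\zeta=\gamma v_R-\Phi_R$. By Lemma 4, its minimum on any compact set tends to infinity in probability. In particular $\mu'_R$ is positive there with high probability, and the second assertion follows from Fact A.

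Since $v_R=\ell+O(1)$,
$$z=\zeta-\tfrac\gamma2(v_R-\ell)+O\big(\ell^{-3/4}(1+|\zeta|)\big),\qquad R^de^{-\gamma z}=\mu_R\exp\Big(O\big(\ell^{-3/4}(1+|\zeta|)\big)\Big).$$
On $\{|\zeta|\le\ell^{2/3}\}$, both $z/\zeta$ and $R^de^{-\gamma z}/\mu_R$ therefore tend to one uniformly, in probability. Under $\mu_R(p)\,d\mathbb P$, the variable $\zeta(p)$ is centred Gaussian with variance $v_R(p)$. So the expected contribution of $\{|\zeta|>\ell^{2/3}\}$ to each integral is $O(e^{-c\ell^{1/3}})$. With Fact A, this proves the first and third assertions.

On a cube of side $1/R$, Dudley's bound gives $\mathbb E\sup\tilde\Phi_R\le C$. Gaussian concentration then gives
$$\mathbb E\sup e^{-\gamma z}\le Ce^{d\ell(\sigma_\pm^2-2\sigma_\pm)}\le CR^{-d}.$$
There are $O(R^d)$ such cubes, and $z\le3\gamma\ell$ with high probability. This proves the fourth assertion. ∎

## 5. Proof of Theorem 1

### 5.1 Limit points of the cluster measures

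On $Q_R$ put $\tilde Y=Y^0-\gamma v/2$. Then
$$\tilde Y-\gamma\ell/2=\sqrt{v/\ell}\,(Y_R-\gamma\ell)+O(1/\ell).$$
By Lemma 6, $\gamma J_R(b)=\sqrt\ell\,R^{-d}\,\mathbb E\max e^{\gamma(\tilde Y-b)}+o(1)$.

Decompose this expectation according to the almost surely unique maximizer $x$ of $\tilde Y$. Under the probability measure $e^{\gamma\tilde Y(x)}d\mathbb P$, the field $\tilde Y(x)-\tilde Y(x+\cdot)$ has the law of $\chi$ on $Q_R-x$. Hence
$$\gamma J_R(b)=\frac{\sqrt\ell}{R^d}\sum_{x\in Q_R}\mathbb E\Big[\max_{u\in Q_R-x}e^{-\gamma(\chi(u)+b(x+u))};\ \chi\ge0\text{ on }Q_R-x\Big]+o(1).\tag{9}$$

Sites outside the core contribute $O(\ell^{-1/2})$. For the other sites, $B_{R'}\subset Q_R-x\subset B_R$. Taking $b=0$ gives
$$\sqrt\ell\;\mathbb P(\mathcal A_R)-o(1)\le\gamma\Lambda(0)\le\sqrt\ell\;\mathbb P(\mathcal A_{R'})+o(1).$$
Now $\log R'\sim\ell$, and $R'$ takes every large integer value. Thus the mass of $\nu_r$ tends to $\kappa:=\gamma\Lambda(0)<\infty$, and $\sqrt\ell\,\mathbb P(\mathcal A_{R'}\setminus\mathcal A_R)\to0$.

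For a stationary barrier $\beta$, let $F_{\beta,r}(\omega)=\mathbb E\max_{B_r}e^{-\gamma(\omega+\beta)}$, where the expectation is over $\beta$. By (9) and the last estimate,
$$\nu_{R'}(F_{\beta,R'})-o(1)\le\gamma\Lambda(\beta)\le\nu_R(F_{\beta,R})+o(1).$$
Consequently
$$\nu_r(F_{\beta,r})\longrightarrow\gamma\Lambda(\beta).\tag{10}$$

**Clusters are localized.** Tile $\mathbb Z^d$ by a uniformly shifted grid of cubes of side $\rho$. Let $\beta_\rho$ equal $0$ or $\infty$ on each cube, independently and with equal probabilities. For fixed $R$, we have $\mathbb EI_R(\beta_\rho)\to I_R(0)/2$ as $\rho\to\infty$. By (7), $\gamma\Lambda(\beta_\rho)\to\kappa/2$.

No site outside $B_\rho$ shares a cube with the origin. So, when $\omega(0)=0$,
$$F_{\beta_\rho,r}(\omega)\ge\tfrac12+\tfrac14\max_{B_r\setminus B_\rho}e^{-\gamma\omega}.$$
By (10),
$$\lim_{\rho\to\infty}\limsup_{r\to\infty}\int\max_{B_r\setminus B_\rho}e^{-\gamma\omega}\,\nu_r(d\omega)=0.\tag{11}$$

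**The measures $\nu_r$ are tight.** Fix $u$. The field $x\mapsto2Y^0(x)-Y^0(x+u)$ on $Q_R^\circ$ is $(\ell,C_u)$-logarithmic after rescaling by $R$. It therefore satisfies (5), which gives
$$\sqrt\ell\,R^{-d}\,\mathbb E\max_{x\in Q_R^\circ}e^{\gamma(2\tilde Y(x)-\tilde Y(x+u))}\le C_u.$$
Decomposing as in (9), the left side is at least $(1-o(1))\int e^{\gamma\omega(u)}\nu_R(d\omega)$. Thus every coordinate is tight.

**There are no ties.** Fix $u\ne0$ and put $V=\phi(u)+\phi(-u)$. Then
$$\begin{aligned}k(w):=\operatorname{Cov}(\phi(w),V)&=2a(w)+2a(u)-a(w+u)-a(w-u)\\&=\tfrac12\operatorname{Var}\big(\phi(w+u)-\phi(w)-\phi(u)\big)\ge0.\end{aligned}$$
Also $k(u)>0$. Otherwise stationarity of the increments would give $\phi(ju)=j\phi(u)$, contradicting the logarithmic growth of $a$.

Write $\chi=\chi'+Vk/\operatorname{Var}V$, with $\chi'$ independent of $V$. For $r\ge|u|_\infty$ and given $\chi'$, the event $\mathcal A_r$ is either empty or of the form $\{V\ge V_0\}$. On it, $\chi(u)<\epsilon$ forces $V\le V_0+C\epsilon$. Moreover,
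$$\mathbb P\big(V_0\le V\le(V_0+C\epsilon)\wedge M\mid\chi'\big)\le C_M\,\epsilon\;\mathbb P(V\ge V_0\mid\chi').$$
It follows that $\nu_r(\omega(u)<\epsilon,\ \omega(-u)<M)\le C_{u,M}\,\epsilon$ for $\epsilon\le1$.

Now let $\nu$ be any weak limit point of $(\nu_r)$. It has mass $\kappa$. By (11) and the last estimate, it has the support properties in (a). By (10) and (11), for every stationary barrier,
$$\Lambda(\beta)=\frac1\gamma\int\mathbb E\sup_{\mathbb Z^d}e^{-\gamma(\omega+\beta)}\,\nu(d\omega)=\iint\mathbb P(h-\omega\not\le\beta)\,e^{-\gamma h}\,dh\,\nu(d\omega).\tag{12}$$
In particular, $\Lambda(\beta-c)=e^{\gamma c}\Lambda(\beta)$ for constants $c$. We prove (b) with this $\nu$, and then deduce that $\nu$ is unique.

### 5.2 Laplace functionals as barrier probabilities

Let $\mathcal E$ be the locally compact space obtained from $[-\infty,\infty]^{\mathbb Z^d}$ by removing the constant configuration $-\infty$. On $D\times\mathcal E$ define
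$$\hat\eta_N=\sum_{x\in D_N}\delta_{(x/N,\,X_N(x+\cdot)-m_N)},\qquad\hat\eta=\sum_{(p,h,\omega)\in\eta}\ \sum_{x\in\mathbb Z^d}\delta_{(p,\,h-\omega(x+\cdot))}.$$
The second measure is locally finite because $\omega(u)\to\infty$.

Call a function $g(p)\mathbf 1\{y\not\le b\}$ on $D\times\mathcal E$ *elementary* if $0\le g\in C_c(D)$ and $b$ is a barrier that is finite at only finitely many sites. Let $F=\sum_jg_j(p)\mathbf 1\{y\not\le b^j\}$ be a finite sum of elementary functions.

Mark each pair $(x,j)$ independently with probability $1-e^{-g_j(x/N)}$, and put
$$\beta_N(w)=\min\{b^j(w-x):(x,j)\text{ is marked}\}.$$
The field lies below $m_N+\beta_N$ exactly when every pair $(x,j)$ with $X_N(x+\cdot)-m_N\not\le b^j$ is unmarked. Therefore
$$e^{-\hat\eta_N(F)}=\mathbb P(X_N\le m_N+\beta_N\mid X_N).\tag{13}$$
Let $\beta^p$ be the stationary barrier obtained with the constant marking probabilities $1-e^{-g_j(p)}$. By (12),
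$$\Lambda(\beta^p)=\iint\Big(1-e^{-\sum_xF(p,\,h-\omega(x+\cdot))}\Big)e^{-\gamma h}\,dh\,\nu(d\omega).\tag{14}$$
This is a continuous, compactly supported function of $p$.

Fix $\psi\in C_c^\infty(D)$ and put $k(p)=\int\mathcal C(p,q)\psi(q)\,dq$. By (H1) and (H3), $\operatorname{Var}\langle X_N,\psi\rangle$ tends to $V_\psi=\operatorname{Var}\langle\Phi,\psi\rangle$. Tilting by $e^{\langle X_N,\psi\rangle}$ shifts $X_N(x)$ by $k(x/N)+o(1)$, locally uniformly.

The normalized field $X_N'=X_N\sqrt{n/\operatorname{Var}X_N}$ satisfies (H1)–(H3), with $f=0$ and the same $a$ and $\mathcal C$. By (13),
$$\mathbb Ee^{\langle X_N,\psi\rangle-\hat\eta_N(F)}=e^{V_\psi/2+o(1)}\,\mathbb P\Big(X'_N\le m_N+\beta_N-\big(k+\tfrac\gamma2f\big)(\cdot/N)+o(1)\Big).$$

Apply Proposition 8 conditionally on $\beta_N$. For fixed $R$, the values of $I_R$ on the blocks are bounded and have finite range of dependence. On a block near $Np$, the law of $\beta_N$ converges in total variation to that of $\beta^p$. By the law of large numbers, the integral in Proposition 8 converges in probability, as $N\to\infty$, to
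$$\int\mathbb EI_R\big(\beta^p-k(p)-\tfrac\gamma2f(p)\big)\,\mu'_R(p)_+\,dp.$$
Let $R\to\infty$, using (7) and Fact A. We obtain
$$\begin{aligned}\lim_N\mathbb Ee^{\langle X_N,\psi\rangle-\hat\eta_N(F)}&=e^{V_\psi/2}\,\mathbb E\exp\Big(-\int e^{\gamma k(p)}\Lambda(\beta^p)\,Z(dp)\Big)\\&=\mathbb E\exp\Big(\langle\Phi,\psi\rangle-\int\Lambda(\beta^p)\,Z(dp)\Big)=\mathbb Ee^{\langle\Phi,\psi\rangle-\hat\eta(F)}.\end{aligned}$$
The second equality is the Cameron–Martin formula: by Fact A, shifting $\Phi$ by $k$ multiplies $\mu'$ by $e^{\gamma k}$. The third equality is (14).

This proves joint convergence in law of $\langle X_N,\psi\rangle$ and the integrals of finitely many elementary functions. Now let $F\in C_c(D\times\mathcal E)$. Choose an elementary $F_0$ equal to one on its support. By uniform continuity, $F$ is within $\epsilon$ of a linear combination of functions $g(p)\mathbf 1\{y\le b\}$, each depending on finitely many coordinates. Multiply this combination by $F_0$ and use
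$$\mathbf 1\{y\le b\}\mathbf 1\{y\not\le b^0\}=\mathbf 1\{y\not\le b\wedge b^0\}-\mathbf 1\{y\not\le b\}.$$
This gives a linear combination $F'$ of elementary functions with $|F-F'|\le\epsilon F_0$. Since $\hat\eta_N(F_0)$ is tight, $(\langle X_N,\psi\rangle,\hat\eta_N)$ converges in law to $(\langle\Phi,\psi\rangle,\hat\eta)$ in the vague topology.

### 5.3 Conclusion

By Skorokhod representation, assume this convergence is almost sure. Choose an arbitrarily large open set $O\Subset D$ and an arbitrarily large $H$ such that $\hat\eta$ does not charge the boundary of $O\times\{y(0)>-H\}$. For large $N$, the measures $\hat\eta_N$ and $\hat\eta$ have the same finite number of atoms in this set, and the atoms converge.

For each atom $(p,h,\omega)$ of $\eta$ with $p\in O$ and $h>-H$, there are therefore sites $x_N$ with
$$x_N/N\to p,\qquad X_N(x_N+\cdot)-m_N\to h-\omega.$$
Different atoms have different positions $p$, since $Z$ is non-atomic. By counting, the sites $x_N+u$ with $h-\omega(u)>-H$ exhaust the level set $\{x\in O_N:X_N(x)>m_N-H\}$.

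So this level set consists of clusters of bounded diameter, at mutual distances of order $N$. As there are no ties, $x_N$ is the highest site of its cluster. Away from $\partial O$, the $x_N$ are thus exactly the $r_N$-local maxima above $m_N-H$. Hence $\eta_N\to\eta$, which proves (b).

If $\kappa$ were zero, the maximum of $X_N-m_N$ over a closed cube in $D$ would tend to $-\infty$ in probability. This contradicts Fact B, so $\kappa>0$.

The law of $\eta$ is the limit of the laws of $\eta_N$, so it does not depend on the chosen limit point $\nu$. It determines $\nu$, because for compact $K$ and Borel $E$,
$$\mathbb P\big(\eta(K\times[0,\infty)\times E)=0\big)=\mathbb Ee^{-Z(K)\nu(E)/\gamma}.$$
The limit point is therefore unique, which proves (a).

Under (B), the variables $(\max X_N-m_N)_+$ are tight. Exhausting $D$ by relatively compact sets, (b) gives
$$\mathbb E\exp\big(-\kappa\gamma^{-1}e^{-\gamma t}Z(D)\big)\ge\limsup_N\mathbb P(\max X_N\le m_N+t).$$
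Letting $t\to\infty$ shows that $Z(D)<\infty$ almost surely. Hence, with high probability, neither $\eta_N$ nor $\eta$ has an atom above a given level near $\partial D$. This proves (c). ∎

## 6. Fractional Gaussian fields

We work on $N^{-1}\mathbb Z^d$, with
$$\langle u,v\rangle_N=N^{-d}\sum_pu(p)v(p),\qquad\hat u(\vartheta)=N^{-d}\sum_pu(p)e^{-ip\cdot\vartheta}.$$
Let $\mathcal L_N$ be the operator with symbol $\Sigma_N(\vartheta)=N^{2s}\Sigma(\vartheta/N)$. On $\mathbb T_N=[-\pi N,\pi N]^d$ we have $\Sigma_N\asymp|\vartheta|^{2s}$, and $\Sigma_N\to|\vartheta|^{2s}$ pointwise.

Let $\mathcal G_Nv$ be the solution of $\mathcal L_Nu=v$ in $D$ that vanishes outside $D$. Put $\delta^q=N^d\mathbf 1_{\{q\}}$ and $G_N(p,q)=\mathcal G_N\delta^q(p)$. Then
$$\operatorname{Cov}(\varphi_N(x),\varphi_N(y))=N^{2s-d}G_N(x/N,y/N),$$
and
$$\langle v,\mathcal G_Nv\rangle_N=\max_{u=0\text{ off }D}\big(2\langle v,u\rangle_N-\langle u,\mathcal L_Nu\rangle_N\big).\tag{15}$$
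The covariance operator $\mathcal G$ of the continuum field is given by the analogous supremum over $u\in C_c^\infty(D)$, with symbol $|\vartheta|^{2s}$.

### 6.1 A compactly supported parametrix

Fix a compact $K\subset D$. Choose even functions $\psi_0,\psi_1\in C_c^\infty(\mathbb R^d)$, equal to one near zero, with $K+\operatorname{supp}\psi_1\subset D$. Define lattice functions by
$$\hat E_N=(1-\psi_0)/\Sigma_N\ \text{ on }\mathbb T_N,\qquad P_N=\psi_1E_N,\qquad e_N=\delta^0-\mathcal L_NP_N.$$
Write $\langle\vartheta\rangle=1+\operatorname{dist}(\vartheta,2\pi N\mathbb Z^d)$. Uniformly in large $N$, the periodic function $\hat E_N$ satisfies $|\nabla^j\hat E_N|\le C_j\langle\vartheta\rangle^{-2s-j}$. Also,
$$\hat P_N(\vartheta)=(2\pi)^{-d}\int_{\mathbb R^d}\hat\psi_1(\vartheta')\hat E_N(\vartheta-\vartheta')\,d\vartheta'.$$
The Schwartz function $(2\pi)^{-d}\hat\psi_1$ has integral one, and all its higher moments vanish. Taylor's formula, with $\langle\vartheta\rangle\le\langle\vartheta-\vartheta'\rangle(1+|\vartheta'|)$, gives
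$$|\hat P_N-\hat E_N|\le C_j\langle\vartheta\rangle^{-j}\qquad\text{for every }j.\tag{16}$$

The same bounds hold for $\hat e_N=\psi_0-\Sigma_N(\hat P_N-\hat E_N)$ and for $\hat P_N\hat e_N$. All these transforms converge pointwise. By Fourier inversion and dominated convergence, the functions $P_N-E_N$, $e_N$ and $P_N*e_N$ converge uniformly to smooth functions with bounded derivatives. Call the second limit $e$.

### 6.2 Proof of Theorem 2

Let $s=d/2$.

**Step 1: weak convergence of the Green function.** For $v,v'\in C(\bar D)$, we claim that
$$\langle v,\mathcal G_Nv'\rangle_N\to\langle v,\mathcal Gv'\rangle.\tag{17}$$
This is a form of [DS, Theorem 1.1]. We include a short proof. By polarization, take $v=v'$.

If $u$ vanishes outside $D$, then $|\hat u|^2\le C\langle u,u\rangle_N$. So a fixed small ball of frequencies carries at most half of $\langle u,u\rangle_N$. It follows that $\langle u,u\rangle_N\le C\langle u,\mathcal L_Nu\rangle_N$, and hence $\|\mathcal G_N\|\le C$.

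Testing (15) with $u\in C_c^\infty(D)$ gives the lower bound in (17). For the upper bound, let $u_N$ be the maximizers. The measures $N^{-d}\sum_pu_N(p)\delta_p$ have bounded variation. Along subsequences they converge weakly to a measure $u$ on $\bar D$, so $\hat u_N\to\hat u$ pointwise. By Fatou's lemma,
$$(2\pi)^{-d}\int|\vartheta|^d|\hat u|^2\le\liminf\,\langle u_N,\mathcal L_Nu_N\rangle_N<\infty.$$
Thus $u\in H^{d/2}(\mathbb R^d)$, with support in $\bar D$. Since $D$ is Lipschitz, $u$ lies in the $H^{d/2}(\mathbb R^d)$-closure of $C_c^\infty(D)$ [Mc, Theorem 3.29]. This proves (17).

**Step 2: pointwise asymptotics.** Let superscripts denote translation. For lattice points $q\in K$,
$$G_N(\cdot,q)=P_N^q+\mathcal G_Ne_N^q,$$
because both sides solve the same Dirichlet problem. Use this identity twice, together with the symmetry of $\mathcal G_N$. For $p,q\in K$ this gives the exact formula
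$$G_N(p,q)=P_N(p-q)+(P_N*e_N)(p-q)+\langle e_N^p,\mathcal G_Ne_N^q\rangle_N.$$
The family $\{e^p:p\in K\}$ is compact in $C(\bar D)$. By (17) and $\|\mathcal G_N\|\le C$, the last term converges uniformly to $\langle e^p,\mathcal Ge^q\rangle$, which is smooth in $(p,q)$. Hence $G_N(p,q)-E_N(p-q)$ converges uniformly on $K\times K$ to a smooth function.

With $a$ as in Theorem 2, Fourier inversion gives
$$E_N(u/N)=E_N(0)-c_da(u)+(2\pi)^{-d}\int\psi_0(\vartheta)\frac{1-\cos(\vartheta\cdot u/N)}{\Sigma_N(\vartheta)}\,d\vartheta.$$
The integral converges, locally uniformly in $u/N$, to a smooth function. The difference $\Sigma(\vartheta)^{-1}-|\vartheta|^{-d}=O(|\vartheta|^{2-d})$ is integrable on $[-\pi,\pi]^d$. Polar coordinates and the Riemann–Lebesgue lemma therefore give constants $c$ and $a_\infty$ with
$$E_N(0)=c_d\log N+c+o(1),\qquad a(u)=\log|u|+a_\infty+o(1)\quad(|u|\to\infty).$$

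Altogether, there is $L\in C^\infty(D\times D)$ such that, uniformly for $x,y\in K_N$,
$$\operatorname{Cov}(X_N(x),X_N(y))=\log N-a(x-y)+a_\infty+L(x/N,y/N)+o(1).$$
This gives (H1)–(H3) with $f(p)=L(p,p)+a_\infty$. By (17), $c_d\,\mathcal C$ is the kernel of $\mathcal G$.

**Step 3: the boundary.** Let $D'$ be a ball containing a closed cube that contains $\bar D$. Let $X_N'$ be the normalized field on $D'$. Conditioning on its values outside $D_N$ expresses $X'_N$ as $X_N$ plus an independent centred Gaussian field. For $S\subset D_N$, that field is nonnegative at the maximizer of $X_N$ on $S$ with probability at least one half. Thus
$$\mathbb P(\max_SX_N>t)\le2\,\mathbb P(\max_SX'_N>t).$$
By Step 2, Fact B applies to $X_N'$ on the cube. Since $\partial D$ has Lebesgue measure zero, the last inequality in Fact B gives (B). ∎

### 6.3 Proof of Theorem 3

Let $2s<d$. Let $\varphi_\infty$ be the stationary Gaussian field with spectral density $(2\pi)^{-d}\Sigma^{-1}$, and let $\rho$ be its correlation function. A dyadic decomposition, using $|\nabla^j\Sigma^{-1}|\le C_j|\vartheta|^{-2s-j}$, gives $|\rho(x)|\le C|x|^{2s-d}$. The spectral measure is absolutely continuous, so $\rho_*=\sup_{x\ne0}|\rho(x)|<1$.

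Removing the constraint in (15) shows that $\operatorname{Cov}\varphi_N\le\operatorname{Cov}\varphi_\infty$ as quadratic forms. We can therefore write $\varphi_\infty=\varphi_N+U_N$ on $D_N$, with $U_N$ an independent centred Gaussian field.

Let $K\subset D$ be a finite union of closed cubes. For $x\in K_N$, test (15) with $v=\delta^{x/N}$ and $u=P_N^{x/N}$. By (16) and the local integrability of $|\vartheta|^{-2s}$,
$$\operatorname{Var}U_N(x)\le\frac{N^{2s-d}}{(2\pi)^d}\int_{\mathbb T_N}\Sigma_N\big|\hat P_N-\Sigma_N^{-1}\big|^2\le CN^{2s-d}.$$
Hence $b_N\max_{K_N}|U_N|\to0$ in probability.

Put $t_N=b_N+t/b_N$. Then $\mathbb P(\mathcal N>t_N)\sim e^{-t}/|D_N|$ and $e^{-t_N^2}\le CN^{-2d}\log N$. The normal comparison lemma [LLR, Theorem 4.2.1] gives
$$\Big|\mathbb P\big(\max_{K_N}\varphi_\infty\le\sqrt{v_\infty}\,t_N\big)-\mathbb P(\mathcal N\le t_N)^{|K_N|}\Big|\le CN^d\sum_{0<|x|\le CN}|\rho(x)|\,e^{-t_N^2/(1+|\rho(x)|)}.$$
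For small $\epsilon$, the terms with $|x|\le N^\epsilon$ contribute at most $N^{d+\epsilon d-2d/(1+\rho_*)+o(1)}\to0$. The other terms contribute $O(N^{-\epsilon(d-2s)}\log N)$. Therefore
$$\mathbb P\big(\max_{K_N}\varphi_N\le\sqrt{v_\infty}\,t_N\big)\to\exp\big(-e^{-t}|K|/|D|\big).$$
Since $\operatorname{Var}\varphi_N\le v_\infty$, an exceedance outside $K_N$ has probability at most $e^{-t}|D\setminus K|/|D|+o(1)$. Let $K$ increase to $D$. ∎
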